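\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ax}{\operatorname{Ax}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Two-generator subgroups of free Burnside groups]
{Two-generator subgroups of free Burnside groups of large odd exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

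\subjclass[2020]{Primary 20F50, 20F06, 20E07}

\begin{abstract}
We prove that, for every sufficiently large prime $n$, any two non-commuting elements of the free Burnside group $B(m,n)$ generate a subgroup isomorphic to $B(2,n)$. We also show that, for every sufficiently large odd multiple $n$ of $3$, some two-generator subgroup of $B(m,n)$ is not a Burnside product of two cyclic groups. Thus Ivanov's Problem 11.36(a) in the Kourovka Notebook has an affirmative answer for prime exponents and a negative answer in general.
\end{abstract}
\maketitle

\section{Introduction}

Let $F_m$ be the free group of rank $m\ge2$ and let $n$ be an odd integer. For a group $G$, write $G^n$ for the subgroup generated by all $n$-th powers. The {\it free Burnside group} is $B(m,n)=F_m/F_m^n$, and the {\it Burnside product} of groups $A$ and $A'$ of exponent dividing $n$ is $(A*A')/(A*A')^n$. By the theorem of Novikov and Adian, $B(m,n)$ is infinite when $n$ is large \cite{Adian}.

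The Nielsen--Schreier theorem fails for these groups. Ol'shanskii showed that a proper nontrivial normal subgroup of $B(m,n)$ is never a free Burnside group (see the introduction of \cite{Atabekyan2}), so it fails even for finitely generated subgroups. Nevertheless free subgroups are plentiful. Shirvanyan \cite{Shirvanyan} embedded every $B(m,n)$ in $B(2,n)$. Atabekyan \cite{Atabekyan} and Ivanov \cite{Ivanov} found free Burnside subgroups inside every non-cyclic subgroup, and Ol'shanskii and Osin \cite{OO} showed that suitable conjugates of given elements generate a Burnside product. In all these results the generators are specially chosen. Here we determine the subgroup generated by an {\it arbitrary} pair of elements, when $n$ is a large prime.

Part of our method parallels the work of Lee and Sakuma \cite{LS} on conjugacy in the Heckoid groups $\la a,b\mid u_r^n\ra$. They normalize the boundary words of an annular diagram so that neither contains most of a relator, deduce that the diagram is a thin ring of cells, and then compare the two words cell by cell. We argue similarly for two loops in a graph of rank two, at each stage of the hyperbolic approximation of $B(m,n)$ due to Delzant and Gromov \cite{DG} and Coulon \cite{Coulon}. In our setting the cells cannot be ruled out. Instead we cut the annulus at the cells and count the generators that the pieces need.

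Section~\ref{sec:results} states the results, and Section~\ref{sec:review} recalls the approximation. Section~\ref{sec:sc} develops the small cancellation arguments and a structure theorem for two-generator subgroups. Section~\ref{sec:tech} sets up an induction and proves the lemmas it requires. The induction is carried out in Sections~\ref{sec:compact} and \ref{sec:tree}, and Section~\ref{sec:end} deduces the main results.

\section{Main results}\label{sec:results}

The following question was posed by S.~V.~Ivanov in 1990.

\begin{question}[{\cite[Problem 11.36(a)]{Kourovka}}]\label{question}
Let $n$ be a sufficiently large odd integer. Is every two-generator subgroup of $B(m,n)$ isomorphic to a Burnside product of two cyclic groups?
\end{question}

The closest earlier result that we know is the following.

\begin{proposition}[\cite{Atabekyan,Ivanov}]
If $n$ is odd and sufficiently large, then every non-cyclic subgroup of $B(m,n)$ contains a subgroup isomorphic to $B(2,n)$.
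\end{proposition}

The answer to Question~\ref{question} turns out to depend on the prime divisors of $n$.

\begin{maintheorem}\label{main}
There is an integer $n_0$ such that the following hold for all $m\ge2$ and all odd $n\ge n_0$.
\begin{enumerate}
\item If $n$ is prime, then every two-generator subgroup of $B(m,n)$ is cyclic or isomorphic to $B(2,n)$.
\item If $3$ divides $n$, then some two-generator subgroup of $B(m,n)$ is not isomorphic to a Burnside product of two cyclic groups.
\end{enumerate}
\end{maintheorem}

In particular, for a large prime $n$, every retract of $B(2,n)$ is a free Burnside group. We obtain (1) from a more general theorem, which also applies to closed orientable surface groups of genus at least two.

\begin{theorem}\label{general}
Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group whose three-generator subgroups are all free and quasi-convex. For every sufficiently large prime $n$, every two-generator subgroup of $\Gamma/\Gamma^n$ is cyclic or isomorphic to $B(2,n)$.
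\end{theorem}

We do not treat composite exponents prime to $3$, and we do not claim that the given pair of generators is a free basis.

Several ideas in the proof are borrowed. The dichotomy in Theorem~\ref{structure} follows Delzant \cite{Delzant}. Lifting short generators to the previous stage of the approximation is a technique of Coulon and Sela \cite{CS}, who single out roots as the main obstacle to lifting relations. Section~\ref{sec:tree} overcomes this obstacle in rank two, and the cuts made there are tracks in the sense of Dunwoody \cite{Dunwoody}. Main Theorem~\ref{main}(2) rests on the known fact that a commutator in $\ZZ/3*\ZZ/3$ can be a cube \cite{CER}.

\section{Hyperbolic approximations and review of basic facts from \cite{Coulon}}\label{sec:review}

We use standard hyperbolic geometry freely \cite{GH}. The stable translation length of an isometry $g$ is denoted by $[g]$. If $g$ is loxodromic, $\Ax(g)$ is a geodesic joining its fixed points. In a $\delta$-hyperbolic length space, ``geodesic'' means $(1,\delta)$-quasi-geodesic.

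\begin{theorem}[{\cite[Sections 3, 6 and 7]{Coulon}, \cite[Proposition 10.1]{CSt}}]\label{approx}
There is $\delta\ge1$ with the following property. Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group and let $\rho$ be sufficiently large. Then there are $\lambda\in(0,1/4)$, $\epsilon>0$ and a function $R(\cdot)$ such that, for every sufficiently large odd $n$, the group $\Gamma/\Gamma^n$ is the direct limit of epimorphisms $\Gamma=G_0\to G_1\to\cdots$, where $G_k$ acts properly and cocompactly on a geodesic $\delta$-hyperbolic space $X_k$. Consecutive terms $(G,X)$ and $(\bar G,\bar X)$ satisfy the following.
\begin{enumerate}
\item Virtually cyclic subgroups of $G$ are cyclic, finite subgroups have order dividing $n$, and $[g]\ge\epsilon$ for every loxodromic $g$. Two elements which move both ends of a geodesic of length $R(d)$ by at most $d$ generate a cyclic group.
\item For each maximal cyclic subgroup $\la v\ra$, with $v$ loxodromic of translation length at most a fixed multiple of $\delta$, attach to the rescaled space $\lambda X$ a hyperbolic cone of radius $\rho$ over the cylinder of $v$. The cylinder is a $v$-invariant quasi-convex set at Hausdorff distance $O(\delta)$ from $\Ax(v)$ in $X$. The resulting length space $\dot X$ is $\delta$-hyperbolic, and $v$ moves the points of its cone by at most $\delta$.
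\item Let $\CC$ be the set of apices, let $\la v_c\ra$ be the stabilizer of $c\in\CC$, and put $N=\la v_c^n\mid c\in\CC\ra$. Then $\bar G=G/N$, $\bar X=\dot X/N$ and $N\cap\la v_c\ra=\la v_c^n\ra$. A nontrivial element of $N$ moves each $z\in\dot X$ by at least $\min\{d(z,\CC),\rho/10\}$.
\item An $O(\delta)$-quasi-convex subset of $\bar X$ which avoids the $\rho/4$-balls about the images of the apices lifts isometrically to $\dot X$, and its stabilizer lifts isomorphically to the stabilizer of the lift.
\end{enumerate}
\end{theorem}

The last assertion of (1) expresses the uniform bound on Coulon's invariant $A(G,X)$. It matters that $\lambda$, $\epsilon$ and $R$ are independent of $n$. This is achieved by fixing the auxiliary exponent $n_1\le n$ in the induction step.

\begin{convention}
We fix $\Gamma$ as in Theorem~\ref{general}. A quantity is {\it small}, or $O(\delta)$, if it is at most an absolute constant times $\delta$. We take $\rho$ much larger than the finitely many small constants used below. A quantity is {\it bounded} if it has an upper bound independent of $k$ and $n$. The prime $n$ is chosen last, so that $T_c:=n[v_c]\ge n\epsilon$ is much larger than the finitely many bounded constants used below.

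Bars denote images in $\bar G$ and $\bar X$. The points $\bar c$ are the {\it apices} of $\bar X$, and $X_0$ has no apices. The stabilizer of $\bar c$ is $\la\bar v_c\ra\cong\ZZ/n$. Distinct apices are at least $2\rho$ apart, so an element which moves a point of the $0.9\rho$-ball about an apex by a small amount fixes that apex. The map $X\to\bar X$ is $\lambda$-Lipschitz.
\end{convention}

\begin{lemma}\label{csa}
Every nontrivial element of $G_k$ lies in a unique maximal cyclic subgroup, and this subgroup is malnormal.
\end{lemma}

\begin{proof}
It suffices to show that the normalizer of a nontrivial cyclic subgroup $E$ is virtually cyclic, and hence cyclic. This is standard if $E$ is infinite. If $E$ were finite with infinite normalizer, then a loxodromic element normalizing $E$ would generate with $E$ a non-cyclic virtually cyclic group.
\end{proof}

For $c\in\CC$ and $z\in\dot X-\{c\}$, project $z$ radially to $X$ and then to a nearest point of $\Ax(v_c)$. Let $\theta_c(z)\in\mathbb R$ be the coordinate of this point, in the metric of $X$.

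\begin{lemma}\label{cone}
The following hold.
\begin{enumerate}
\item Radial projection to $X$ multiplies the length of a path avoiding the balls $B(c,\delta)$ by a bounded factor. In particular, if $v_c^j$ moves a point at distance $s\in[10\delta,0.9\rho]$ from $c$ by at most $s$, then $|j|$ is bounded.
\item In $\dot X$, a geodesic of $X$ lies at bounded Hausdorff distance from a geodesic of $\dot X$ with the same ends.
\item A geodesic of $\dot X$ avoiding $B(c,\delta)$ has bounded image under $\theta_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from the form of the cone metric and from $[v_c]\ge\epsilon$.

(2) Triangles formed by geodesics of $X$ are slim in $\dot X$. Since cylinders are quasi-convex, a geodesic of $X$ whose ends are a bounded distance apart in $\dot X$ has bounded diameter there. These two properties imply (2), by \cite[Proposition 3.1]{Bowditch}.

(3) Every other cone has bounded image under $\theta_c$, by Theorem~\ref{approx}(1). Together with (1), this handles the part of the geodesic within any bounded distance of $c$. By (2), the ends of each remaining part are joined by a geodesic of $X$ far from $\Ax(v_c)$, and such a geodesic has small projection to $\Ax(v_c)$.
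\end{proof}

The {\it angle} $\angle_c(\gamma)$ of a geodesic $\gamma$ of $\dot X$ is the diameter of $\theta_c(\gamma-B(c,10\delta))$.

\section{Small cancellation theory}\label{sec:sc}

\subsection{Basic definitions and preliminary facts}

The next lemma plays the role of the one-layer diagrams in \cite{LS}. Its jumps correspond to the cells.

\begin{lemma}\label{band}
Let $\kappa\ge\delta$ be small. Suppose that $\gamma,\gamma'$ are paths in $\dot X$ and $\bar g\in\bar G$ satisfies $d(\bar g\bar\gamma(t),\bar\gamma'(t))<\kappa$ for all $t$. Call $t$ regular if $d(\gamma(t),\CC)\ge100\kappa$.
\begin{enumerate}
\item For regular $t$, some lift $g(t)$ of $\bar g$ sends $\gamma(t)$ within $\kappa$ of $\gamma'(t)$, and no other lift sends it within $50\kappa$. The lift $g(t)$ is constant on intervals of regular parameters.
\item If $t,t'$ are regular and $\gamma([t,t'])\subset B(c,\rho/2)$, then the jump $g(t)^{-1}g(t')$ lies in $\la v_c^n\ra$.
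\item If this jump is nontrivial and $\gamma,\gamma'$ are geodesics, then $\angle_c(\gamma)+\angle_{c'}(\gamma')>0.9T_c$, where $c'=g(t)c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Theorem~\ref{approx}(3). In (2), the path $\gamma'([t,t'])$ stays within $\rho/2+\kappa$ of a single apex, and both $g(t)$ and $g(t')$ send $c$ to it. Finally, a nontrivial power of $v_c^n$ shifts $\theta_c$ by at least $T_c$, up to a bounded error. This and Lemma~\ref{cone}(1) give (3).
\end{proof}

\begin{lemma}\label{torsion}
{\rm(1)} A nontrivial element of $\bar G$ fixes at most one apex.

{\rm(2)} Suppose that each of $h,h'\in G$ moves some point of $\dot X$ by a small amount, and that $\bar g\bar h\bar g^{-1}=\bar h'\ne1$. Then $g\la h\ra g^{-1}\cap\la h'\ra\ne1$ for some lift $g$ of $\bar g$.
\end{lemma}

\begin{proof}
(1) Such an element moves a geodesic between two fixed apices by a small amount, so it fixes every apex near that geodesic. Between two consecutive ones, Lemma~\ref{band} gives a lift fixing two distinct points of $\CC$. This contradicts Lemma~\ref{csa}.

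(2) Let $z,z'$ be the points in question. Suppose that $\bar h$ fixes no apex. Then the geodesic from $\bar z$ to $\bar g^{-1}\bar z'$, which $\bar h$ moves by a small amount, is far from the apices. Its lift from $z$ ends at $g^{-1}z'$ for some lift $g$, and Lemma~\ref{band}(1) gives $h=g^{-1}h'g$. If $\bar h$ fixes an apex $\bar c$, the same argument along $[\bar z,\bar c]$ shows that $h$ fixes a lift $c$ of $\bar c$. Likewise $h'$ fixes a lift $c'$ of $\bar g\bar c$. Choose $g$ with $gc=c'$.
\end{proof}

\begin{lemma}\label{reduced}
If a geodesic $\gamma$ of $\dot X$ satisfies $\angle_c(\gamma)\le0.6T_c$ for all $c$, then $\bar\gamma$ is a $\rho/100$-local $(1,O(\delta))$-quasi-geodesic. Hence it is a quasi-geodesic at small Hausdorff distance from a geodesic.
\end{lemma}

\begin{proof}
Let $p,q\in\gamma$ satisfy $d(p,tq)<d(p,q)\le\rho/100$ for some $t\in N$. By Theorem~\ref{approx}(3), $q$ is within $\rho/50$ of an apex $c$, and $t\in\la v_c^n\ra$. Either one of $p,q$ lies in $B(c,10\delta)$, or $|\theta_c(p)-\theta_c(tq)|>0.3T_c$ and $[p,tq]$ meets $B(c,\delta)$ by Lemma~\ref{cone}(3). In both cases $d(p,tq)\ge d(p,q)-O(\delta)$.
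\end{proof}

\begin{definition}
For $H\le G_k$ and a loxodromic $u\in G_k$, let $D(H,u)\in[0,\infty]$ be the diameter of the projection to $\Ax(u)$ of the set of fixed points of loxodromic elements of $H$. It is infinite if this set contains an end of $\Ax(u)$. A subgroup $H\le G$ is {\it tight} if, for each $c\in\CC$, either $v_c\in H$ or $D(H,v_c)\le T_c/10$. We put $N_H=\la v_c^n\mid v_c\in H\ra\le H^n$.
\end{definition}

Any two of these fixed points are approximated by the two fixed points of a single element of $H$. So, up to a small error, $D(H,u)$ is the supremum of the lengths along which axes of elements of $H$ follow $\Ax(u)$.

\begin{proposition}\label{tight}
Suppose that $H\le G$ is tight.
\begin{enumerate}
\item Every coset of $N_H$ in $H$ contains an element $h$ of one of two kinds. Either $h$ is not loxodromic on $\dot X$, and so moves some point by a small amount. Or $\bar h$ is loxodromic, and the axis of $h$ in $\dot X$ has angle at most $0.6T_c$ at every $c$, and at most $0.2T_c$ if $v_c\notin H$.
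\item $H\cap N=N_H$.
\item If $\bar g\bar H\bar g^{-1}\cap\bar H\ne1$, then $gHg^{-1}\cap H\ne1$ for some lift $g$ of $\bar g$.
\item There is a bounded constant $K_0$ such that, if $M\ge1$ is an integer, $K\ge K_0$ and $D(\bar H,\bar u)\ge M[\bar u]+K$, then $D(H,u)\ge M[u]+K$ for some lift $u$ of $\bar u$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $h$ whose translation length in $X$ is within $1$ of the infimum over the coset, and suppose that $h$ is loxodromic on $\dot X$. By Lemma~\ref{cone}(3), its axis has angle $D(\la h\ra,v_c)$ at $c$, up to a bounded error. This settles the case $v_c\notin H$.

Suppose that $v_c\in H$ and $D(\la h\ra,v_c)>0.55T_c$. This overlap exceeds $[h]$ by at most a bounded amount, since $\la v_c,h^{-1}v_ch\ra$ is not cyclic. So one period of $\Ax(h)$ follows $\Ax(v_c)$ for a length of $0.54T_c$. Then one of $v_c^{\pm n}h$ has translation length less than $[h]-0.07T_c$, a contradiction. Finally $\bar h$ is loxodromic by Lemma~\ref{reduced}.

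(2) If $h$ is as in (1) and $\bar h=1$, then $h$ moves a point by a small amount. So $h=1$ or $1\ne h\in\la v_c^n\ra$ for some $c$. In the latter case $D(H,v_c)=\infty$, whence $v_c\in H$.

(3) Let $\bar g\bar h\bar g^{-1}=\bar h'\ne1$, with $h,h'$ as in (1). By Lemma~\ref{torsion}(2), we may assume that $\bar h$ is loxodromic. Pass to large powers, and apply Lemma~\ref{band} to the two axes in $\dot X$ along one period, beginning far from the apices. We obtain lifts $g_0,\dots,g_s$ of $\bar g$, and $g_s=h'g_0h^{-1}$ by uniqueness. By Lemma~\ref{band}(3), each jump occurs where $v_c\in H$ or $v_{c'}\in H$. Thus $g_s=t'g_0t$ with $t,t'\in N_H$, and $g_0(th)g_0^{-1}=t'^{-1}h'\ne1$.

(4) Choose $\bar h\in\bar H$ whose axis follows that of $\bar u$ for a length of $M[\bar u]+K-O(\delta)$. Lift $\bar h$ by (1), and lift $\bar u$ by (1) applied to the tight group $G$. Let $\gamma$ and $\gamma'$ be the axes of $u$ and $h$ in $\dot X$. Apply Lemma~\ref{band}, with $\bar g=1$, between regular parameters $t_0,t_1$ near the ends of the overlap. After conjugating $u$ by an element of $N$, we have $g(t_0)=1$. Jumps occur only where $v_{c'}\in H$, so $g(t_1)\in N_H$.

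Follow $\gamma'$ up to $t_0$, then $\gamma$ up to $t_1$, and then $g(t_1)^{-1}\gamma'$. This path is a local $(1,O(\delta))$-quasi-geodesic, because its image in $\bar X$ is. Its ends $\xi,\xi'$ are fixed points of conjugates of $h$ in $H$. So there is $z\in\gamma$ such that $z$ and $u^Mz$ lie between the projections of $\xi$ and $\xi'$ to $\gamma$, at distance at least $K/3$ from both. By Lemma~\ref{cone}(2), the map $X\to\dot X$ preserves centres of triangles, and hence these projections, up to a bounded error $C$. Therefore $D(H,u)\ge M[u]+2(K/3-C)/\lambda-O(\delta)$. This is at least $M[u]+K$ when $K$ is large.
\end{proof}

\subsection{Structure theorem and its corollary}

Let $E=\la x\ra$ be a nontrivial cyclic subgroup of $G_k$. If $E$ is infinite, its {\it core} is $E\cdot\Ax(x)$. If $E$ is finite, its core is the apex fixed by $E$ if there is one, and an $E$-orbit of small diameter otherwise. Let $Y(E)=Y(x)$ be the union of the core and of all shortest geodesics to it from points moved at most $100\delta$ by some nontrivial element of $E$. This set is $E$-invariant and $O(\delta)$-quasi-convex. Each of its points is moved at most $[x]+O(\delta)$ by a nontrivial element of $E$. It equals the core if $[x]>100\delta$.

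\begin{lemma}\label{thin}
The set $Y(E)$ lies within a bounded distance of the core.
\end{lemma}

\begin{proof}
Since $[g]\ge\epsilon$, a point moved a bounded amount by a loxodromic $g$ is at bounded distance from $\Ax(g)$. This settles the infinite case.

For finite $E$, we prove by induction on $k$ that every point $p$ lies within $C+d(p,gp)$ of the core, for all $g\in E-\{1\}$ and a bounded $C$. There is nothing to prove in $G_0$. Let $\bar g\in\bar G$ be of order $n$, and let $\bar o$ lie in the core. After moving $\bar p$ a distance $d(\bar p,\bar g\bar p)$ towards $\bar o$, we may assume that $\bar g$ moves $[\bar p,\bar o]$ by less than a small $\kappa$. Let $\bar q=\bar o$, unless $\bar o$ is an apex, in which case let $\bar q$ be the point of this geodesic at distance $100\kappa$ from $\bar o$. (If there is no such point, we are done.)

By Lemmas~\ref{band} and \ref{torsion}(1), a lift $g$ moves a lift of $[\bar p,\bar q]$ by less than $\kappa$. So $g$ moves the radial projections $p',q'\in X$ of its ends by a bounded amount. If $g$ has finite order, induction gives $d(\bar p,\bar q)\le2\lambda C+C'$, with $C'$ bounded and independent of $C$. Otherwise $p'$ is at bounded distance from some $g^iq'$, and $d(\bar q,\bar g^i\bar q)$ is small, so $d(\bar p,\bar q)\le C'$. As $2\lambda<1$, a large $C$ works.
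\end{proof}

We now fix small constants $L_1$ and $L_2$ with $\delta\ll L_1\ll L_2$, and call $\la x\ra\neq 1$ {\it thin} if $[x]\le4L_2$.

\begin{definition}\label{def:types}
Let $H$ be a non-cyclic two-generator subgroup of $G_k$.

(1) The {\it size} of $H$ is the infimum of $\max\{d(p,xp),d(p,yp)\}$ over all $p\in X_k$ and all generating pairs $(x,y)$.

(2) $H$ is {\it $R$-compact} if it has a generating pair $(x,y)$ with $\la x\ra$ thin, and there is a path of length at most $R$, avoiding the $\rho/2$-balls about the apices, which joins $Y(x)$ either to $yY(x)$, or to $Y(y)$ with $\la y\ra$ thin.

(3) $H$ is {\it tree-like} if $H=\la x\ra*\la y\ra$ and there is a shortest geodesic $e$, from $Y(x)$ to $Y(y)$ or to $yY(x)$, with the properties (a) and (b) below. Let $\TT$ be the Bass--Serre tree of the one-edge splitting with edge $e$, modified as follows: each vertex whose group is not thin is opened into an invariant broken geodesic along the axis. Thus $\TT$ has no leaves and at most three orbits of edges, all with trivial stabilizer. It has at most two orbits of {\it branch points}, with trivial stabilizer, and its other vertices $w$ have thin stabilizers $E_w$. The edges of $\TT$ map equivariantly to $X_k$, by a map $\phi$. For a geodesic $\ell$ of $\TT$, we make $\phi(\ell)$ a path by inserting a geodesic, called a {\it connector}, at each thin vertex. If $\ell$ ends at a thin vertex $w$, the path may end at any point of $Y(E_w)$.
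\begin{enumerate}
\item[(a)] Every path $\phi(\ell)$ is a $(2,O(\delta))$-quasi-geodesic.
\item[(b)] A path $\phi(\ell)$ meets $Y(E_w)$ only if $\ell$ contains $w$.
\end{enumerate}
\end{definition}

\begin{theorem}[Structure Theorem]\label{structure}
Every non-cyclic two-generator subgroup $H$ of $G_k$ is $L_2$-compact or tree-like.
\end{theorem}

\begin{proof}
We begin with two observations. First, let $e$ be a geodesic from $p\in Y(E)$ which realizes the distance of its other end from $Y(E)$, and let $1\ne g\in E$. Then $e$ and $ge$ diverge within distance $O(\delta)$, because otherwise $g$ would move a point outside $Y(E)$ by less than $100\delta$. So $e^{-1}\cdot[p,gp]\cdot ge$ is a $(1,O(\delta))$-quasi-geodesic.

Second, let $E,E'$ be thin, and suppose that a path of length at most $L_2$ from $Y(E)$ to $Y(E')$ meets the $\rho/2$-ball about an apex. Then nontrivial elements of both groups fix that apex. For $E=\la x\ra$ and $E'=\la y\ra$ or $yEy^{-1}$, this makes $\la x,y\ra$ cyclic by Lemma~\ref{csa}. So in these cases such a path avoids the balls automatically.

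\medskip
\noindent{\bf Case 1.} {\it Some generating pair satisfies $d(Y(x),Y(y))\ge L_1$.}
\medskip

Let $e$ be a shortest geodesic between the two sets. The first observation and the local-to-global principle give (a) and (b) for the Bass--Serre tree of $\la x\ra*\la y\ra$. In particular $H$ is this free product, and it is tree-like.

\medskip
\noindent{\bf Case 2.} {\it Every generating pair satisfies $d(Y(x),Y(y))<L_1$.}
\medskip

Choose a generating pair with $[x]$ minimal. Let $e=[p,yq]$, with $p,q\in Y(x)$, be a shortest geodesic from $Y(x)$ to $yY(x)$, and let $d$ be its length.

Suppose that $d<L_2$. If $[x]>4L_2$, then $Y(x)$ is the core, and some $yx^i$ moves a point by at most $[x]/2+L_2+O(\delta)<[x]$. This contradicts minimality. So $\la x\ra$ is thin and $H$ is $L_2$-compact.

Suppose that $d\ge L_2$. The translates of $e$ leaving $Y(x)$ are $ge$ and $gy^{-1}e^{-1}$, for $g\in\la x\ra$. If $e$ follows no $gy^{-1}e^{-1}$ for more than $2L_1$, then $H$ is tree-like as in Case 1, since $L_1\ll L_2$. Otherwise we may assume $g=1$, after replacing $y$ by $yg^{-1}$. Then $y$ sends the point of $e$ at distance $2L_1$ from $p$ close to the point at distance $2L_1$ from $yq$. Hence $[y]\le d-4L_1+O(\delta)$, whereas $y$ moves each point of $Y(x)$ by at least $d$. If $[y]>100\delta$, it follows that $d(Y(x),Y(y))\ge L_1$, which is excluded. So $[x]\le[y]\le100\delta$, and $H$ is $L_2$-compact.
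\end{proof}

\begin{corollary}\label{size}
{\rm(1)} An $R$-compact subgroup of $G_k$ has size bounded in terms of $R$. If $k\ge1$, it is the image of a two-generator subgroup of $G_{k-1}$ whose size is bounded in terms of $R$.

{\rm(2)} Let $H$ be tree-like, and let $H_0\le H$ be a two-generator subgroup of size at most $s$. Suppose that $H$ is obtained from $H_0$ by successively adjoining roots of nontrivial elements. Then the lengths of the edges of $\TT$ and the size of $H$ are bounded in terms of $s$.
\end{corollary}

\begin{proof}
(1) Let $E$ be thin, and let $p,q\in Y(E)$ lie outside the $\rho/2$-balls. By Lemma~\ref{thin}, paths of bounded length avoiding the $\rho/4$-balls join $p$ to $Eq$, and to $xp$ for a suitable generator $x$ of $E$. Indeed, we can use geodesics if $E$ fixes no apex. If $E=\la\bar v_c\ra$, we take $x=\bar v_c$ and travel by way of the sphere of radius $\rho/2$ about $\bar c$. So there are a generating pair $(x,y)$ and paths from $p$ to $xp$ and $yp$ which avoid the $\rho/4$-balls and have length bounded in terms of $R$. Lift these paths and apply Lemma~\ref{cone}(1).

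(2) Each edge of $\TT/H$ defines a nontrivial free splitting of $H$. A root of a nontrivial element of a vertex group lies in that vertex group, so $H_0$ is elliptic in none of these splittings. The union of $\phi(\TT)$ and the sets $Y(E_w)$ is invariant and quasi-convex, so generators of $H_0$ move one of its points by at most $s+O(\delta)$. The two corresponding paths in $\TT$ must cover $\TT/H$. Now apply (a) and Lemma~\ref{thin}.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

\begin{lemma}\label{rigid}
For each small $d$, there are bounded $R_0$ and $Q$ with the following property. Suppose that a geodesic of $X_k$ either has length at least $R_0$, or has length at least $\rho/4$ and passes within $0.6\rho$ of an apex. Then at most $Q$ elements of $G_k$ move both of its ends by at most $d$.
\end{lemma}

\begin{proof}
In the first case, these elements lie in one cyclic group by Theorem~\ref{approx}(1). If nontrivial, this group is infinite by the inequality in the proof of Lemma~\ref{thin}, so there are at most $2d/\epsilon+1$ of them. In the second case, they move by a small amount a point whose distance from the apex lies in $[\rho/20,0.6\rho]$. So they fix the apex, and Lemma~\ref{cone}(1) applies.
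\end{proof}

\begin{lemma}\label{overlap}
There is a bounded $R_1\ge L_2$ with the following property. For each $s$ there are $K_1,K_2$, bounded in terms of $s$, such that if $H$ is tree-like, not $R_1$-compact and of size at most $s$, and if $D(H,u)\ge K_1[u]+K_2$, then $u^j\in H$ for some $1\le j\le K_1$.
\end{lemma}

\begin{proof}
Take a small $d$ which dominates the small errors below, and call a path {\it rigid} if the geodesic between its ends satisfies a hypothesis of Lemma~\ref{rigid}. Choose $R_1$ so that subpaths of length $R_1$ of the paths $\phi(\ell)$ are rigid.

Cut a path $\phi(\ell)$ into {\it stretches} by deleting the connectors at vertices with finite stabilizer. These connectors have bounded length. A stretch between two of them is a translate of $e$, or of a path which follows $e$, runs along $Y(y)$ and returns along $y^ie$ with $i\ne0$ (after interchanging $x$ and $y$ if necessary). If its length is less than $R_1$, then it meets the $\rho/2$-ball about an apex, since $H$ is not $R_1$-compact. At most one of the two finite vertex groups fixes that apex, so one end of the stretch is at least $0.9\rho$ away from it. Thus the stretch is rigid.

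Up to the action of $H$ and small errors, stretches have boundedly many subpaths of length at most $R_1$. Indeed, edges have bounded length by Corollary~\ref{size}(2), branch points have valence at most four, and infinite thin vertex groups translate by at least $\epsilon$. So there are a bounded number of rigid paths $\sigma$ and a bounded $K$ with the following property: every segment of length $K$ on the axis of an element of $H$ passes close to an $H$-translate of some $\sigma$.

Take $K_2=K+O(\delta)$. There is a segment $J\subset\Ax(u)$ of length $K$ such that $J,uJ,\dots,u^{K_1}J$ all lie close to such an axis. So, for $0\le i\le K_1$, some $u^{-i}h_i\sigma_i$ with $h_i\in H$ lies close to $J$. If $K_1$ is large, then more than $Q$ indices have the same $\sigma_i$ and, up to $\delta$, the same positions of the ends along $J$. By Lemma~\ref{rigid}, two of the elements $u^{-i}h_i$ coincide.
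\end{proof}

From now on {\it compact} means $R_1$-compact. Let $C_1$ bound the sizes in Corollary~\ref{size}(1) for $R=R_1$, and let $C_2\ge C_1$ bound the size in Corollary~\ref{size}(2) for $s=C_1$. The following theorem is proved by induction on $k$ in Sections~\ref{sec:compact} and \ref{sec:tree}.

\begin{theorem}\label{induction}
There are a bounded integer $K_1$ and a bounded $K_2\ge K_0$ such that every non-cyclic two-generator subgroup $H$ of every $G_k$ satisfies the following.
\begin{enumerate}
\item[(A)] $H/H^n\cong B(2,n)$.
\item[(B)] If $gHg^{-1}\cap H\ne1$, then $\la H,g\ra$ is generated by two elements.
\item[(C)] If $H$ has size at most $C_2$ and $D(H,u)\ge K_1[u]+K_2$, then $u^j\in H$ for some $1\le j\le K_1$.
\end{enumerate}
\end{theorem}

For the rest of this section, assume that Theorem~\ref{induction} holds in $G=G_k$.

\begin{lemma}\label{closure}
Let $H_0\le G$ be a non-cyclic two-generator subgroup of size at most $C_1$, and let $U$ be a set of loxodromic elements. There are two-generator groups $H_0<H_1<\dots<H_t=H$ such that
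\begin{enumerate}
\item $H_{i+1}=\la H_i,u\ra$, where $u\in U$ and $u^j\in H_i$ for some $1\le j\le K_1$;
\item $H$ contains every $u\in U$ with $D(H,u)\ge K_1[u]+K_2$.
\end{enumerate}
Moreover $H$ has size at most $C_2$.
\end{lemma}

\begin{proof}
As long as (2) fails for $H_i$, adjoin an offending $u$. By (C), this is a step as in (1). The new group is generated by two elements by (B), and has size at most $C_2$ by Theorem~\ref{structure} and Corollary~\ref{size}.

Suppose that the process never stops. There are finitely many conjugacy classes of subgroups of size at most $C_2$, so $H_i\subsetneq gH_ig^{-1}$ for some $i$ and $g$. Then no positive power of $g$ normalizes $H_i$, and in particular $g$ is loxodromic. Since $g^{-q}H_ig^q\le H_i$ for all $q\ge0$, we have $D(H_i,g)=\infty$. So a positive power of $g$ lies in $H_i$ by (C), a contradiction.
\end{proof}

Let $\rk$ denote the least number of generators. By (B) and Lemma~\ref{csa}, we have the following two rules.
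\begin{enumerate}
\item[(R1)] If $\rk A\le2$ and $gAg^{-1}\cap A\ne1$, then $\rk\la A,g\ra\le\rk A$.
\item[(R2)] If $\rk A+\rk A'\le3$ and $A\cap A'\ne1$, then $\rk\la A,A'\ra\le\rk A+\rk A'-1$.
\end{enumerate}

\begin{definition}
A {\it system} consists of a subgroup $A\le G$, an $A$-set $\Lambda$ with finitely many orbits, and an equivariant map $c:\Lambda\to\CC$. Its {\it weight} is $\rk A-1+\nu/2$, where $\nu$ is the number of free orbits.

A {\it band} from $(A,\Lambda)$ to $(A',\Lambda')$ consists of $g\in G$, $l_1,l_2\in\Lambda$ and $l_1',l_2'\in\Lambda'$ with $c(l_1)\ne c(l_2)$ and $gc(l_i)=c(l_i')$. {\it Attaching} the band produces a new system. If the two systems are distinct, its group is $\la gAg^{-1},A'\ra$ and its set is induced from $g\Lambda\sqcup\Lambda'$. If they are the same, its group is $\la A,g\ra$ and its set is induced from $\Lambda$. In both cases we then identify $gl_i$ with $l_i'$ equivariantly, for $i=1,2$. These identifications are the {\it ends} of the band. If $l_i'=al_i$ lie in one free orbit, then $a^{-1}g\in\la v_{c(l_i)}\ra$ is the {\it holonomy} of the $i$-th end.
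\end{definition}

\begin{lemma}\label{merge}
Suppose that a band joins distinct systems of weights at most $\mu$ and $\mu'$, where $\mu,\mu'\ge0$ and $\mu+\mu'\le1$, or joins a system of weight at most $\mu\le1$ to itself. Suppose that each holonomy has the form $v_c^j$ with $|j|<n/2$. Then the new system has weight at most $\mu+\mu'$, respectively $\mu$.
\end{lemma}

\begin{proof}
Attaching the band raises the sum of the numbers $\rk-1$ by at most one. So we may assume that the number of free orbits drops by at most one, and we must show that this sum does not rise.

Suppose that one end, taken alone, does not lower the number of free orbits. If its holonomy is defined and trivial, then $g\in A$. Otherwise it joins two non-free orbits. Their stabilizers give nontrivial subgroups of one infinite cyclic group, so $gAg^{-1}\cap A'\ne1$, and (R1) or (R2) applies. Thus we may assume that each end alone lowers the number by one, while the two together also lower it by one. Then some free orbit is involved in both ends.

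\medskip
\noindent{\bf Case 1.} {\it The systems are distinct.}
\medskip

By symmetry $l_2=al_1$ lie in a free orbit, where $a\ne1$. If $l_1',l_2'$ lie in one free orbit, the merged orbit must remain free, so $gag^{-1}\in A'$ and (R2) applies. Otherwise both lie in non-free orbits. Since $gag^{-1}$ sends $c(l_1')$ to $c(l_2')$, rule (R1) shows that $A''=\la A',gag^{-1}\ra$ has rank at most $\rk A'$. Apply (R2) to $gAg^{-1}$ and $A''$.

\medskip
\noindent{\bf Case 2.} {\it The systems coincide.}
\medskip

There is a free orbit, so $A$ is cyclic. Let $Z$ be the maximal cyclic subgroup containing $A$, with $Z=1$ if $A=1$. We show that $g\in Z$. Note that each of the conditions
\[
gag^{-1}\in Z\ \ (1\ne a\in A),\qquad gag\in Z\ \ (a\in A) \tag{$*$}
\]
implies this. For the first use Lemma~\ref{csa}. For the second use also that $(ga)^2\in Z$ and that $G$ has no involutions. The same holds with $g^{-1}$ in place of $g$.

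If both ends join the same two distinct free orbits, then the merged orbit remains free, and this gives one of the conditions $(*)$.

Otherwise exactly one free orbit $Al$ is involved, and $A\ne1$ because $l_1\ne l_2$. Put $v=v_{c(l)}$. Each end yields a nontrivial element of $\la v\ra$. An end joining $Al$ to a non-free orbit yields an element of $s^{-1}As$, for some $s\in g^{\pm1}A$. An end joining $Al$ to itself yields an element $\tau\in AgA$, conjugate to its holonomy. There are three possibilities.

If both ends are of the first kind, then $s_2s_1^{-1}\in Z$. As $l_1\ne l_2$ and $l_1'\ne l_2'$, this is one of the conditions $(*)$.

If there is one end of each kind, then $s\tau s^{-1}\in Z$. This is a relation in the two-generator group $\la Z,g\ra$ in which $g$ has exponent sum one. By (A), this group is cyclic.

If both ends are of the second kind, write $l_i=a_il$ and $l_i'=a_i'l$, so that $a_i'^{-1}ga_i=v^{j_i}$. Then $v^{j_2}=a'v^{j_1}a$, where $a'\in A$ and $a=a_1^{-1}a_2\ne1$. If $j_1=j_2$, then $v^{j_1}\in Z$ by Lemma~\ref{csa}. Otherwise $j_1\not\equiv j_2\pmod n$, so $\la A,v\ra$ is cyclic by (A). In either case $g\in Z$.
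\end{proof}

\section{Proof of Theorem~\ref{induction} for the case when $k=0$ or $H$ is compact}\label{sec:compact}

Let $k=0$. Then $H$ is free, which gives (A). In (B), the free group $\la H,g\ra$ has three generators satisfying a nontrivial relation, so its rank is two. For (C), there are finitely many conjugacy classes of subgroups of size at most $C_2$, and they are quasi-convex. So, if $K_2$ is large, there are $z\in\Ax(u)$ and an orbit $Hp$ such that $z,uz,\dots,u^{K_1}z$ lie at bounded distance from $Hp$. If $K_1$ is large, then two of the cosets $u^{-i}H$ coincide, because the action is proper and cocompact.

We now fix $K_1$ and $K_2\ge K_0$ large enough for this argument and for Lemma~\ref{overlap} with $s=C_2$. By our choice of $n$, we have $K_1<n$ and $K_1[v_c]+K_2\le T_c/10$.

Assume that Theorem~\ref{induction} holds in $G$, and let $\bar H\le\bar G$ be compact. By Corollary~\ref{size}(1), it has a lift $H_0$ of size at most $C_1$. Apply Lemma~\ref{closure} with $U=\{v_c\mid c\in\CC\}$. The resulting group $H$ is tight. Its image is still $\bar H$, since $\bar v_c$ has prime order $n>K_1$. Now (A), (B) and (C) pass from $H$ to $\bar H$ by Proposition~\ref{tight}(2), (3) and (4), respectively. \qed

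\section{Proof of Theorem~\ref{induction} for the case when $H$ is tree-like}\label{sec:tree}

Assume that Theorem~\ref{induction} holds in $G$, and let $\bar H\le\bar G$ be tree-like and not compact. It is a free product of two cyclic groups, each of order $n$ or $\infty$, so (A) holds. Lemma~\ref{overlap} gives (C). To prove (B), let $\bar g\bar h\bar g^{-1}=\bar h'\ne1$ with $\bar h,\bar h'\in\bar H$.

\subsection{Lifting the tree}
Call an apex of $\bar X$ {\it full} if its stabilizer lies in $\bar H$, and {\it ordinary} otherwise. The stabilizer of a full apex is a vertex group of $\TT$. An ordinary apex has trivial stabilizer in $\bar H$, so it is at least $0.9\rho$ away from every $Y(E_w)$.

We lift the graph of groups $\TT/\bar H$. A vertex group $E$ fixing no apex lifts, together with $Y(E)$, by Theorem~\ref{approx}(4). A vertex group $\la\bar v_c\ra$ is replaced by $\la v_c\ra$, and the geodesics from $\bar c$ to the adjacent edges are lifted from $c$. Edges are lifted as paths. This gives a graph of groups whose Bass--Serre tree $\tilde\TT$ has its edges mapped equivariantly to $\dot X$, and a two-generator group $H\le G$ with image $\bar H$.

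Every line $\ell$ of $\TT$ has a lift to $\tilde\TT$ whose edges are joined by lifts of the connectors. At a full apex $\bar c$, this follows by applying Lemma~\ref{band} to the slim triangle spanned by the connector and $\bar c$: the only jumps are powers of $v_c^n$, and these are absorbed in the choice of the lift.

If $\bar h$ has finite order, then $\bar h$ and $\bar h'$ lie in vertex groups. Lemma~\ref{torsion}(2) and (B) in $G$ then finish the proof. So assume that $\bar h$ is loxodromic.

\subsection{Choosing the cuts}
Let $\kappa$ be a small constant which dominates the errors coming from Definition~\ref{def:types}(3) and from hyperbolicity. There are at most two orbits of branch points. So we can choose $r\in\{10^4\kappa,10^5\kappa,10^6\kappa\}$ such that no branch point has distance in $(r,10r]$ from an apex.

Let $\bar c$ be an ordinary apex within $4r$ of $\phi(\TT)$. Let $P_{\bar c}\subset\TT$ be the convex hull of the points mapped within $6r$ of $\bar c$. It is a finite tree without thin vertices, and its branch points are within $r$ of $\bar c$. Its endpoints, called {\it legs}, are at distance $6r$ from $\bar c$. These trees are pairwise disjoint. The {\it shadow} of a leg is the set of points of $\partial\bar X$ reached by lines of $\TT$ as they leave $P_{\bar c}$ through that leg.

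Put $\eta(t)=\exp(-t/(100\delta))$. For each apex $\bar c$, let $d_{\bar c}$ be the standard visual metric on $\partial\bar X$, which is comparable to $\eta$ of the Gromov product at $\bar c$. This family of metrics is $\bar G$-equivariant. We measure each shadow in the metric of its own apex.

\medskip
\noindent{\bf Claim 1.} {\it The sum of the diameters of the shadows, over all $\bar H$-orbits of legs, is at most $\eta(9r)$.}

\begin{proof}
All lines leaving through a leg continue to the end of its edge. If this end is at distance $t$ from the apex, then $t\ge10r$, and the shadow has diameter at most $\eta(t-\kappa)$. For the legs on one oriented edge, the numbers $t$ differ pairwise by at least $\rho$. There are at most six orbits of oriented edges, so the sum is at most $12\eta(10r-\kappa)$.
\end{proof}

For a line $\ell$ of $\TT$ and an apex $\bar c$, let $\omega(\ell,\bar c)$ be the $d_{\bar c}$-distance between the ends of $\phi(\ell)$. If $t=d(\bar c,\phi(\ell))$, then $\eta(t+\kappa)\le\omega(\ell,\bar c)\le\eta(t-\kappa)$. When $P_{\bar c}$ is an arc, the values of $\omega$ on the lines through it lie in an interval whose length is at most the sum of the diameters of its two shadows. By Claim 1, some $\omega_0\in[\eta(3r),\eta(2r)]$ lies in none of these intervals.

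Call $(\ell,\bar c)$ a {\it pass} if $\omega(\ell,\bar c)>\omega_0$, and call an ordinary apex {\it marked} if it occurs in a pass. The following hold.
\begin{enumerate}
\item[(i)] If $t\le r+\kappa$, then $(\ell,\bar c)$ is a pass. Every pass has $t<3r+\kappa$.
\item[(ii)] If $\bar c$ is marked, then $(\ell,\bar c)$ is a pass if and only if $\ell$ crosses $P_{\bar c}$. For an arc, this follows from the choice of $\omega_0$. Otherwise every line crossing $P_{\bar c}$ contains one of its branch points, and (i) applies.
\item[(iii)] If $\bar c$ is full and $(\ell,\bar c)$ is a pass, then $\ell$ contains the vertex fixed by $\bar v_c$. This follows from (b), since $Y(\bar v_c)\supset B(\bar c,\rho)$.
\end{enumerate}

If $\bar h$ or $\bar h'$ fixes a vertex of $\TT$, then its translation length is small, and both axes in $\bar X$ are far from the apices. Otherwise let $\ell,\ell'$ be their axes in $\TT$. Since $\bar g$ sends the ends of $\phi(\ell)$ to those of $\phi(\ell')$, it sends the passes of $\ell$ exactly to those of $\ell'$.

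Lift the two axes to paths invariant under lifts $h,h'\in H$, and apply Lemma~\ref{band}. If there are no passes, then $g(t)$ is a constant $g$ with $ghg^{-1}=h'$, and (B) in $G$ finishes the proof. Otherwise, let $c_i$ and $c_i'$, for $i\in\ZZ$, be the lifted apices of the passes, in order. Between the $i$-th and $(i+1)$-st passes, $g(t)$ is a constant $g_i$, and
\[
g_ic_i=c_i',\qquad g_ic_{i+1}=c_{i+1}',\qquad g_{i+s}=h'g_ih^{-1},
\]
where $s$ is the number of passes in one period.

\subsection{Counting generators}
Cut $\TT/\bar H$ at the legs of the marked apices. The {\it inner pieces} are the trees $P_{\bar c}$, and the other pieces are {\it outer}. For each orbit of full apices, add an inner piece with group $\la\bar v_c\ra$, joined to the corresponding vertex by a {\it formal leg} carrying the same group. Give each piece the weight
\[
b_1+\#\{\text{nontrivial vertex groups}\}-1+\tfrac12\#\{\text{non-formal legs}\},
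\]
where $b_1$ is its first Betti number. The weights are non-negative, because $\TT$ has no leaves, and their sum is $1$.

A lift of an outer piece to $\tilde\TT$ defines a system. Its group is the image in $G$ of the stabilizer of the lift, and its set is induced from the legs, each sent to its lifted apex. The non-formal legs give the free orbits. By (ii) and (iii), the part of either axis between consecutive passes joins two legs of one outer piece. So each $g_i$ with $0\le i<s$, multiplied on both sides by suitable elements of $H$, is a band.

The {\it leg graph} has the orbits of legs as vertices and the $2s$ ends of these bands as edges. A cycle in it has a holonomy in some $\la v_c\ra$, namely the product of the corresponding band elements. After some bands have been attached, the orbits of the resulting systems are the components of the corresponding subgraph. An orbit is free if and only if its component contains no formal leg and all its cycles have trivial holonomy.

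\medskip
\noindent{\bf Claim 2.} {\it The holonomy of a simple cycle without formal legs is $v_c^j$ with $|j|$ bounded.}

\begin{proof}
Develop the cycle into a sequence of points $p_0,\dots,p_q=v_c^jp_0$ of $\dot X$, which are translates of legs at distance $6r$ from $c$. Consecutive points are within $10\kappa$ of each other. In $\partial\bar X$, consecutive shadows share an end of the line which matches them. By Claim 1, their union has diameter at most $2\eta(9r)$. Each $\bar p_i$ is within $\kappa$ of the rays from $\bar c$ to its shadow, so all $\bar p_i$ are within $10\kappa$ of $\bar p_0$. Nontrivial elements of $N$ move $p_i$ by at least $6r$, so induction on $i$ gives $d(p_0,p_i)\le10\kappa$. Apply Lemma~\ref{cone}(1).
\end{proof}

Thus we can attach all the bands, one at a time, by Lemma~\ref{merge}. The weight of each final system is at most the sum of the weights of its outer pieces.

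Next, group the inner pieces into {\it classes}, by joining the pieces of $\bar c_i$ and $\bar c_i'$ for each pass. In each class choose a spanning tree of passes, and use it to move all the apices to one point $\bar c$. Each remaining pass then has a holonomy in $\la\bar v_c\ra$. Let $E=\la\bar v_c\ra$ if one of these holonomies is nontrivial or the class contains a full apex, and let $E=1$ otherwise. By Claim 2, $E\ne1$ whenever a component of the leg graph belonging to the class is not free.

\medskip
\noindent{\bf Claim 3.} {\it If $W$ is the total weight of a class and $\nu$ is the number of its free components, then $\rk E-1+\nu/2\le W$.}

\begin{proof}
An ordinary inner piece with $d$ legs has weight $(d-2)/2$. A pass identifies two distinct legs of it with legs of another piece, or of the same piece. If the class contains full apices, start from them and add the ordinary pieces one at a time. Each adds at most $d-2$ free components, so $\nu\le2W$, as required.

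Otherwise the spanning tree leaves $2W+2$ components, and distinct legs of one piece lie in distinct components. This suffices if $E=1$. If $E\ne1$, add a pass with holonomy $z\ne1$. Each of its two edges either merges two components or makes one non-free. Together they remove two free components, unless both join the same pair of components. In that case they join them in opposite directions and create a cycle with holonomy $z^{\pm2}\ne1$, so again two are removed. Hence $\nu\le2W$.
\end{proof}

Attach an annulus to $\TT/\bar H$ along the loops $\bar h$ and $\bar h'$. The fundamental group of this complex maps onto $\la\bar H,\bar g\ra$. Cut the complex along the leg graph. By van Kampen's theorem, $\la\bar H,\bar g\ra$ is generated by a connected graph of groups. Its vertex groups are the images of the groups $A$ of the final systems and the groups $E$ of the classes. Its edges are the components of the leg graph. Every free edge contributes $1/2$ to the weight at each of its ends, so we have shown that
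\[
\sum(\rk A-1)+\sum(\rk E-1)+\#\{\text{free edges}\}\le1 .
\]

Consider a connected component, with at least one edge, of the subgraph formed by the non-free edges. Replace each of its groups $E$ by $\la v_c\ra\le G$, and lift its edge elements to elements of $G$ carrying apex to apex. Each such element makes the groups at its two ends intersect nontrivially. The sum of $\rk-1$ over the vertices of the component is at most $1$. So, by applying (R1) or (R2) to one edge at a time, we can collapse the component to a single vertex without raising this sum. Only free edges remain, and the displayed inequality gives $\rk\la\bar H,\bar g\ra\le2$.

This proves (B). By Theorem~\ref{structure}, the induction is complete. \qed

\section{Proof of Theorem~\ref{general} and Main Theorem~\ref{main}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $S$ be a non-cyclic two-generator subgroup of $\Gamma/\Gamma^n$, and lift its generators to $\Gamma$. Each map $X_k\to X_{k+1}$ is $\lambda$-Lipschitz. So, for large $k$, their images generate a subgroup $H_0\le G_k$ of size at most $C_1$.

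Call a subgroup $H$ of some $G_l$ {\it closed} if it contains every loxodromic $u$ with $D(H,u)\ge K_1[u]+K_2$. Lemma~\ref{closure}, with $U$ the set of all loxodromic elements, enlarges $H_0$ to a closed two-generator subgroup $H$. Its image in $\Gamma/\Gamma^n$ is still $S$, since the roots adjoined have degree less than the prime $n$.

A closed subgroup is tight, and its image at the next stage is closed by Proposition~\ref{tight}(4). So Proposition~\ref{tight}(2) shows inductively that the kernel of $H\to G_l$ lies in $H^n$ for all $l\ge k$. Therefore $S\cong H/H^n$, and this is $B(2,n)$ by Theorem~\ref{induction}(A).
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main}]
(1) For odd $n\ge665$, the group $B(m,n)$ embeds in $B(2,n)$ \cite{Shirvanyan}. Apply Theorem~\ref{general} to $\Gamma=F_2$.

(2) We use the following facts, valid for large odd $n$. In $B(m,n)$, finite subgroups and centralizers of nontrivial elements are cyclic \cite{Adian}. In a Burnside product of two cyclic groups, an element which is not conjugate into a factor lies in a cyclic subgroup of order $n$ (see \cite{AdianProducts} or \cite[Section 36]{Olshanskii}).

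Let $a,b$ be two members of a basis, and put
\[
\alpha=a^{n/3},\qquad\beta=b^{n/3},\qquad x=\alpha\beta^{-1},\qquad y=\alpha^{-1}\beta,\qquad H=\la x,y\ra .
\]
The image of $\la\alpha,\beta\ra$ in the abelianization of $B(m,n)$ is $(\ZZ/3)^2$. So there is a homomorphism $\la\alpha,\beta\ra\to\ZZ/3$ sending $\alpha$ and $\beta$ to $1$. Its kernel is $H$, as one checks in $\ZZ/3*\ZZ/3$. From $\alpha^3=\beta^3=1$ we obtain
\[
xyx^{-1}y^{-1}=z^3,\qquad\text{where } z=\alpha^{-1}(\alpha^{-1}\beta^{-1})\alpha\notin H .
\]
If $z^3=1$, then $H$ is finite, and so is the non-cyclic group $\la\alpha,\beta\ra$. This is impossible.

Suppose that $H$ is a Burnside product of two cyclic groups. The nontrivial commutator $z^3$ is not conjugate into a factor, so it lies in a cyclic subgroup of $H$ of order $n$. This subgroup must be the whole centralizer of $z^3$ in $B(m,n)$. Hence $z\in H$, a contradiction.
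\end{proof}

\begin{remark}
If $9$ does not divide $n$, then (2) needs no cited facts. In that case $H$ maps onto a subgroup $(\ZZ/3)^2$ of $B(2,3)$. If $H$ were a Burnside product of two cyclic groups, it would therefore map onto the non-abelian group $B(2,3)$. But the commutator of $x$ and $y$ is a cube, so its order divides $n/3$ and is prime to $3$. Thus every quotient of $H$ of exponent $3$ is abelian.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Adian} S. I. Adian, {\em The Burnside problem and identities in groups}, Springer-Verlag, Berlin, 1979.

\bibitem{AdianProducts} S. I. Adian, {\em Periodic products of groups}, Trudy Mat. Inst. Steklov. {\bf 142} (1976), 3--21.

\bibitem{Atabekyan} V. S. Atabekyan, {\em Simple and free periodic groups}, Vestnik Moskov. Univ. Ser. I Mat. Mekh. (1987), no. 6, 76--78.

\bibitem{Atabekyan2} V. S. Atabekyan, {\em Mazurov's question on fixed points of automorphisms of free Burnside groups}, arXiv:2609.33941.

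\bibitem{Bowditch} B. H. Bowditch, {\em Uniform hyperbolicity of the curve graphs}, Pacific J. Math. {\bf 269} (2014), 269--280.

\bibitem{CER} L. P. Comerford, C. C. Edmunds and G. Rosenberger, {\em Commutators as powers in free products of groups}, Proc. Amer. Math. Soc. {\bf 122} (1994), 47--52.

\bibitem{Coulon} R. Coulon, {\em On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. {\bf 24} (2014), 251--345, arXiv:1302.6933.

\bibitem{CS} R. Coulon and Z. Sela, {\em Equations in Burnside groups}, arXiv:2112.07409.

\bibitem{CSt} R. Coulon and M. Steenbock, {\em Product set growth in Burnside groups}, J. \'Ec. polytech. Math. {\bf 9} (2022), arXiv:2102.10885.

\bibitem{Delzant} T. Delzant, {\em Sous-groupes \`a deux g\'en\'erateurs des groupes hyperboliques}, Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991, 177--189.

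\bibitem{DG} T. Delzant and M. Gromov, {\em Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. {\bf 1} (2008), 804--836.

\bibitem{Dunwoody} M. J. Dunwoody, {\em The accessibility of finitely presented groups}, Invent. Math. {\bf 81} (1985), 449--457.

\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), {\em Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, Boston, 1990.

\bibitem{Ivanov} S. V. Ivanov, {\em On subgroups of free Burnside groups of large odd exponent}, Illinois J. Math. {\bf 47} (2003), arXiv:math/0210191.

\bibitem{Kourovka} E. I. Khukhro and V. D. Mazurov (eds.), {\em Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{LS} D. Lee and M. Sakuma, {\em Homotopically equivalent simple loops on $2$-bridge spheres in Heckoid orbifolds for $2$-bridge links {\rm (I)}}, arXiv:1402.6870.

\bibitem{Olshanskii} A. Yu. Ol'shanskii, {\em Geometry of defining relations in groups}, Kluwer, Dordrecht, 1991.

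\bibitem{OO} A. Yu. Ol'shanskii and D. V. Osin, {\em $C^*$-simple groups without free subgroups}, Groups Geom. Dyn. {\bf 8} (2014), arXiv:1401.7300.

\bibitem{Shirvanyan} V. L. Shirvanyan, {\em Embedding the group $B(\infty,n)$ in the group $B(2,n)$}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 40} (1976), 190--208.

\end{thebibliography}
\end{document}
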